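\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Complemented subspaces of $H^1$]{Infinitely many complemented subspaces of the Hardy space $H^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hardy space $H^1$ has infinitely many pairwise non-isomorphic infinite-dimensional complemented subspaces, and that the same holds for $\VMO$ and $\BMO$. The examples in $H^1$ have unconditional bases and form a strictly increasing chain. They come from Riesz potentials on Ahlfors regular Cantor sets whose dimension exceeds the exponent of the kernel. For the Hardy space of the bidisc, restriction to regular sets of fractional dimension produces continuum many isomorphism types.
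\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the question whether the Hardy space $H^1$ has infinitely many complemented subspaces up to isomorphism, and answers it in the affirmative. Only infinite-dimensional subspaces will be counted.

Recall that a subspace of a Banach space is \emph{complemented} if it is the range of a bounded projection. In $L_p$, for $1<p<\infty$ and $p\neq2$, H. P. Rosenthal \cite{R} found new complemented subspaces spanned by independent random variables. G. Schechtman \cite{S} obtained infinitely many isomorphism types from their tensor powers. Later, J. Bourgain, Rosenthal and Schechtman \cite{BRS} obtained uncountably many by iterating disjoint and independent sums transfinitely. These results also cover $H^p$, which is isomorphic to $L_p$ in this range.

Much less is known about $H^1$. Its classical complemented subspaces are built from $\ell_1$, from Hilbert spaces and from the spans $H^1_n$ of the first $n$ generations of Haar functions (see \cite{W,Mbook}). P. F. X. M\"uller \cite{M87} proved that a subsequence of the Haar basis can only span $\ell_1$, $(\sum H^1_n)_{\ell_1}$ or $H^1$. M\"uller and Schechtman \cite{MS} enlarged the list with an analogue of Rosenthal's space and an independent sum of the spaces $H^1_n$; related work can be found in \cite{M03,RW}. To our knowledge, only finitely many isomorphism types have been identified, and the existence of infinitely many has remained open. Both methods used in $L_p$ meet obstacles here. Tensor products lead to the Hardy space of the bidisc, which is not isomorphic to $H^1$ by a theorem of Bourgain \cite{B}. The transfinite construction was recently extended to rearrangement invariant and Hardy spaces by K. Konstantos, P. Motakis and T. Speckhofer \cite{KMS}, who also show that complementation fails in certain spaces close to $L_1$ and $H^1$.

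Our constructions resemble one of F. L. Hern\'andez, E. M. Semenov and P. Tradacete \cite{HST}. They considered Riesz potentials on Ahlfors regular sets, and treated the dimension of the set and the exponent of the kernel as independent parameters. In this way they obtained operators which are strictly singular and non-compact along lines of any positive slope. Dimension appears here as a free parameter twice, although no theorem of \cite{HST} is needed.

First, we construct a block basis of the Haar system whose $\BMO$ norm is controlled by a Riesz potential of exponent $\lambda$ on a Cantor set of dimension $\alpha$. When $0<\lambda<\alpha$, tests on balls show that every scale of the Cantor set is detected by the isomorphic structure, so the number of scales becomes an invariant. Second, on the bidisc we restrict a product structure to a regular subset of dimension $d\in[1,2]$. This changes the slope of a relation between two exponents, and the slope can be recovered from the isomorphism type.

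In Section \ref{s:prel} we recall the necessary facts on $H^1$ and prove some estimates for factorizations between finite-dimensional lattices. Section \ref{s:H1} contains the construction of an infinite chain of complemented subspaces of $H^1$ (Theorem \ref{main}), and the consequences for $\VMO$ and $\BMO$ (Corollary \ref{c:BMO}). In Section \ref{s:bidisc} we show that, in two or more variables, the number of isomorphism types is exactly the continuum (Theorem \ref{mainbidisc}).

\section{Preliminaries}\label{s:prel}

Scalars are complex and dual pairings are bilinear. We write $[N]=\{1,\dots,N\}$, and $|A|$ stands for cardinality or Lebesgue measure according to the context. Given Banach spaces $X$ and $Y$, let
$$
\gamma(X,Y)=\inf\{\|U\|\|V\|:\ U:X\to Y,\ V:Y\to X,\ VU=\mathrm{id}_X\}.
$$
We write $X\prec Y$ when $\gamma(X,Y)<\infty$, that is, when $X$ is isomorphic to a complemented subspace of $Y$. Khintchine's inequality will be used in the form
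\begin{equation}\label{khintchine}
\Big(\sum|c_i|^2\Big)^{1/2}\leq2\,\E\Big|\sum\varepsilon_ic_i\Big|,
\end{equation}
where $(\varepsilon_i)$ are independent random signs.

Let $(h_I)$ be the $L_\infty$-normalized Haar functions, indexed by the dyadic intervals $I\subset[0,1)$. The dyadic spaces $H^1$ and $\BMO$ consist of those $f=\sum c_Ih_I$ for which, respectively,
$$
\|f\|_{H^1}=\int_0^1\Big(\sum_I|c_I|^2\chi_I\Big)^{1/2},\qquad
\|f\|_{\BMO}=\sup_J\Big(\frac1{|J|}\sum_{I\subset J}|c_I|^2|I|\Big)^{1/2}
$$
is finite. The closed span of the Haar functions in $\BMO$ is $\VMO$. The dual of $H^1$ is isomorphic to $\BMO$, and Fefferman's inequality gives an absolute constant $C_0$ such that
\begin{equation}\label{fefferman}
\Big|\int_0^1fg\Big|\leq C_0\|f\|_{H^1}\|g\|_{\BMO}
\end{equation}
for $f\in H^1$ and every finite Haar sum $g$ (cf. \cite[Chapter 1]{Mbook}). By Maurey's theorem \cite{Mau}, $H^1$ is isomorphic to the classical Hardy space $H^1(\T)$. Considering the Haar functions supported in each of the intervals $[2^{-n},2^{-n+1})$, one sees that
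\begin{equation}\label{sums}
\ell_1(H^1)\prec H^1\qquad\text{and}\qquad c_0(\VMO)\prec\VMO.
\end{equation}

Our examples will be $\ell_1$-sums of finite-dimensional spaces. The next standard fact reduces their comparison to a finite-dimensional problem.

\begin{lemma}\label{l:finite}
Let $E,E_1,E_2,\dots$ be finite-dimensional and let $X=(\sum E_n^*)_{\ell_1}$. If $\gamma(E^*,X)<K$ or $\gamma(E,X^*)<K$, then $\gamma\big(E,(\sum_{n\leq r}E_n)_{\ell_\infty}\big)<K$ for some $r$.
\end{lemma}

\begin{proof}
Suppose that $U:E^*\to X$ and $V:X\to E^*$ satisfy $VU=\mathrm{id}$ and $\|U\|\|V\|<K$. If $P_r$ is the projection onto the first $r$ summands, then $VP_rU\to\mathrm{id}$ in norm. For large $r$, the operators $P_rU$ and $(VP_rU)^{-1}V$ factor the identity through $P_rX$ with constant less than $K$, and we take adjoints.

Suppose now that $U:E\to X^*$ and $V:X^*\to E$ satisfy $VU=\mathrm{id}$ and $\|U\|\|V\|<K$. Local reflexivity, applied to $V^*(E^*)\subset X^{**}$ and $U(E)\subset X^*$, gives $W:E^*\to X$ with $\|U\|\|W\|<K$ and $\langle We^*,Ue\rangle=\langle e^*,e\rangle$. Thus $\gamma(E^*,X)<K$, and the first case applies.
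\end{proof}

The norms in the following definition are the case $p=\infty$ of the norms given by partitions and weights of D. Alspach and S. Tong \cite{AT}.

\begin{definition}
Consider a finite set $\Gamma$ covered by a family of non-empty subsets, called cells, each cell $A$ having a weight $\omega(A)>0$. The associated cell space is $\mathbb C^\Gamma$ with the norm
$$
\|y\|=\max_A\Big(\omega(A)\sum_{x\in A}|y(x)|^2\Big)^{1/2}.
$$
Its multiplicity is the largest number of cells with a common point.
\end{definition}

A finite $\ell_\infty$-sum of cell spaces of multiplicity at most $k$ is again such a space. By the bipolar theorem, the dual unit ball of a cell space is the convex hull of the vectors $b$ such that
\begin{equation}\label{atoms}
\operatorname{supp}b\subset A\quad\text{and}\quad\|b\|_2\leq\omega(A)^{1/2}\quad\text{for some cell }A.
\end{equation}

Let $E$ and $Y$ be cell spaces on $T$ and $\Gamma$, respectively, and suppose that
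\begin{equation}\label{factor}
U:E\to Y,\qquad V:Y\to E,\qquad VU=\mathrm{id}_E,\qquad\|U\|\leq1,\qquad\|V\|\leq K.
\end{equation}
Let $(e_t)_{t\in T}$ be the unit vectors of $E$. We regard $u_t=Ue_t$ and $v_t=V^*e_t^*$ as functions on $\Gamma$, and $\pi_t=|u_tv_t|$ as a measure on $\Gamma$. For a cell $A$ of $Y$ and a set $\Delta\subset\Gamma$, put
$$
m_t(A,\Delta)=\omega(A)\sum_{x\in A\cap\Delta}|u_t(x)|^2,\qquad m_t(A)=m_t(A,\Gamma).
$$
Finally, for $G\subset T\times\Gamma$ with sections $G_t=\{x:(t,x)\in G\}$, let
$$
\Pi(G)=\frac1{|T|}\sum_{t\in T}\pi_t(G_t).
$$
The use of the products $|u_tv_t|$ together with square functions is familiar from work on uniqueness of unconditional bases (cf. \cite{BCLT,CK}). We need it in the following form.

\begin{lemma}\label{l:test}
Assume \eqref{factor}.
\begin{enumerate}
\item For every $t\in T$ we have $1\leq\pi_t(\Gamma)\leq K$.
\item For every $\Lambda\subset T$ and every cell $A$ of $Y$ we have $\sum_{t\in\Lambda}m_t(A)\leq\|\chi_\Lambda\|_E^2$.
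\item Let $\mathcal B$ be a partition of $T$ into cells of $E$ of weight $\beta$. If $G\subset T\times\Gamma$ and $\theta>0$ satisfy
$$
\sum_{t\in B}m_t(A,G_t)\leq\theta\beta|B|
$$
for every $B\in\mathcal B$ and every cell $A$ of $Y$, then $\Pi(G)\leq2K\sqrt\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the norms involved are lattice norms. Hence
$$
1=\sum_xu_t(x)v_t(x)\leq\pi_t(\Gamma)\leq\|u_t\|_Y\|v_t\|_{Y^*}\leq K\|e_t\|\|e_t^*\|=K,
$$
which is (1). For (2), we average over signs:
$$
\sum_{t\in\Lambda}m_t(A)=\E\,\omega(A)\sum_{x\in A}\Big|\sum_{t\in\Lambda}\varepsilon_tu_t(x)\Big|^2
\leq\E\Big\|U\Big(\sum_{t\in\Lambda}\varepsilon_te_t\Big)\Big\|_Y^2\leq\|\chi_\Lambda\|_E^2.
$$
For (3), fix $B\in\mathcal B$ and let
$$
f=\Big(\sum_{t\in B}|u_t|^2\chi_{G_t}\Big)^{1/2},\qquad g=\Big(\sum_{t\in B}|v_t|^2\Big)^{1/2}.
$$
By hypothesis, $\|f\|_Y\leq(\theta\beta|B|)^{1/2}$. By \eqref{khintchine} and \eqref{atoms},
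$$
\|g\|_{Y^*}\leq2\,\E\Big\|\sum_{t\in B}\varepsilon_tv_t\Big\|_{Y^*}\leq2K\|\chi_B\|_{E^*}\leq2K(|B|/\beta)^{1/2}.
$$
The Cauchy--Schwarz inequality now gives
$$
\sum_{t\in B}\pi_t(G_t)\leq\sum_xf(x)g(x)\leq2K\sqrt\theta\,|B|,
$$
and it remains to sum over $B\in\mathcal B$.
\end{proof}

\section{Complemented subspaces of $H^1$}\label{s:H1}

Let $k\geq1$ and $N\geq2$ be integers, and let $T=[N]^k$. For $0\leq j\leq k$, let $\mathcal B_j$ be the partition of $T$ according to the first $k-j$ coordinates. Its members have $N^j$ points, and we call them \emph{balls of level $j$}.

\begin{definition}
For $0<\delta<1$, let $E(k,N,\delta)$ be the cell space on $T$, of multiplicity $k+1$, given by
$$
\|a\|^2=\max_{0\leq j\leq k}\ \max_{B\in\mathcal B_j}\ \delta^j\sum_{t\in B}|a_t|^2.
$$
We set $E_{k,n}=E(k,4^n,2^{-n})$ and $X_k=\big(\sum_{n\geq1}E_{k,n}^*\big)_{\ell_1}$.
\end{definition}

\begin{theorem}\label{main}
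For all $k,m\geq1$ the following hold:
\begin{enumerate}
\item $X_k$ has a $1$-unconditional basis and $X_k\prec H^1$;
\item $X_k\prec X_m$ if and only if $k\leq m$.
\end{enumerate}
In particular, $H^1$ has infinitely many pairwise non-isomorphic complemented subspaces.
\end{theorem}

The connection with $H^1$ goes through a Riesz potential. For $s,t\in T$, let $j(s,t)$ be the least level of a ball containing both points, and put
$$
Rf(t)=\sum_{s\in T}\delta^{j(s,t)}f(s).
$$
To explain the name, fix $0<\rho<1$ and write $N=\rho^{-\alpha}$ and $\delta=\rho^\lambda$. Declare two points of the Cantor set $[N]^{\mathbb N}$ to be at distance $\rho^l$ if their longest common initial segment has length $l$. A closed ball of radius $\rho^l$ then has product measure $\rho^{l\alpha}$, so this space is Ahlfors $\alpha$-regular. The set $T$ is its discretization at scale $\rho^k$, and
$$
\delta^{j(s,t)}=\rho^{k\lambda}\operatorname{dist}(s,t)^{-\lambda}\qquad(s\neq t).
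$$
Thus $R$ is a discrete version of the potentials used in \cite{HST}. Grouping the points $s$ according to the value of $j(s,t)$, we get
\begin{equation}\label{potential}
\|a\|^2\leq\big\|R(|a|^2)\big\|_\infty\leq(k+1)\|a\|^2\qquad\text{for }a\in E(k,N,\delta).
\end{equation}

We will realize this kernel by percolation on the tree of balls; for the relation between percolation and potentials on trees, see \cite{L}. The case $k=1$ of the next result, and the idea of placing independent finite blocks one after another in the dyadic filtration, go back to \cite{MS}.

\begin{proposition}\label{p:complemented}
If $\delta=2^{-n}$ for some $n\geq1$ and $E=E(k,N,\delta)$, then
$$
\gamma(E^*,H^1)\leq C_0\sqrt{k+1}\qquad\text{and}\qquad\gamma(E,\VMO)\leq C_0\sqrt{k+1}.
$$
\end{proposition}

\begin{proof}
List the words of length $1,\dots,k$ in the alphabet $[N]$ in lexicographic order, with each word preceding its extensions. Following this list, we distribute the binary digits of a point of $[0,1)$. Each word $\sigma$ receives the next $n$ unused digits, and $\xi_\sigma$ denotes the characteristic function of the set where all of them vanish. A word $t$ of length $k$ receives, immediately afterwards, one more digit. Let $n_t+1$ be the position of this digit and $r_t$ the corresponding Rademacher function.

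All the functions $\xi_\sigma$ and $r_t$ are independent, $\int\xi_\sigma=\delta$, and $n_t$ is strictly increasing in $t\in T$. Let $F_t$ be the set where $\xi_\sigma=1$ for all the $k$ initial segments $\sigma$ of $t$. Then $|F_t|=\delta^k$, and $F_t$ depends only on the first $n_t$ digits. Therefore
$$
g_t:=r_t\chi_{F_t}=\sum\{h_I:\ I\subset F_t,\ |I|=2^{-n_t}\},
$$
and different $g_t$ involve disjoint sets of Haar functions.

We claim that
\begin{equation}\label{BMOestimate}
\Big\|\sum_{s\in T}a_sg_s\Big\|_{\BMO}^2\leq\big\|R(|a|^2)\big\|_\infty\leq(k+1)\|a\|_E^2.
\end{equation}
Write $\sum a_sg_s=\sum c_Ih_I$ and fix a dyadic interval $J$ of length $2^{-l}$. Then
$$
\frac1{|J|}\sum_{I\subset J}|c_I|^2|I|=\sum_{s:\,n_s\geq l}|a_s|^2\frac{|F_s\cap J|}{|J|}.
$$
We may assume that the last sum is not empty. Let $t$ be its first index, and let $s\geq t$. Exactly $j(s,t)$ initial segments of $s$ are not initial segments of $t$. They all come after $t$ in the list, so their digits have positions larger than $n_t\geq l$. The corresponding variables $\xi_\sigma$ are thus independent of $J$, and
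$$
|F_s\cap J|\leq\delta^{j(s,t)}|J|.
$$
Hence the sum is at most $R(|a|^2)(t)$. Together with \eqref{potential}, this proves the claim.

Next, define $\Phi:E^*\to H^1$ by $\Phi b=\delta^{-k}\sum b_tg_t$. Suppose that $b$ is supported in a ball $B\in\mathcal B_j$ and $\|b\|_2\leq\delta^{j/2}$. The words in $B$ share their first $k-j$ initial segments, so the sets $F_t$, $t\in B$, lie in a single set of measure $\delta^{k-j}$. By the Cauchy--Schwarz inequality,
$$
\|\Phi b\|_{H^1}=\delta^{-k}\int_0^1\Big(\sum_{t\in B}|b_t|^2\chi_{F_t}\Big)^{1/2}
\leq\delta^{-k}\,\delta^{(k-j)/2}\,\delta^{k/2}\|b\|_2\leq1.
$$
In view of \eqref{atoms}, we have $\|\Phi\|\leq1$.

The operator $f\mapsto(\int fg_t)_{t\in T}$ from $H^1$ to $E^*$ is a left inverse of $\Phi$. By \eqref{fefferman} and \eqref{BMOestimate}, its norm is at most $C_0\sqrt{k+1}$. This gives the first estimate. For the second, the map $a\mapsto\sum a_tg_t$ from $E$ to $\VMO$ has norm at most $\sqrt{k+1}$. It has the left inverse $g\mapsto(\delta^{-k}\int gg_t)_{t\in T}$, whose norm is at most $C_0\|\Phi\|$ by \eqref{fefferman}.
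\end{proof}

We now show that none of the $k+1$ scales can be dispensed with. The cells of the space $Y$ below are arbitrary; in particular, they need not be nested.

\begin{theorem}\label{t:scales}
Suppose that $N\delta\geq1$. For every cell space $Y$ of multiplicity at most $k$,
$$
\gamma\big(E(k,N,\delta),Y\big)\geq\frac1{2(k+1)}\Big(\delta+\frac1{N\delta}\Big)^{-1/2}.
$$
\end{theorem}

\begin{proof}
Let $E=E(k,N,\delta)$ and $\theta=\delta+(N\delta)^{-1}$, and consider a factorization as in \eqref{factor}. For $0\leq j\leq k$, set
$$
G^j=\big\{(t,x)\in T\times\Gamma:\ m_t(A)\notin(\delta^{j+1},\delta^j]\text{ for every cell }A\ni x\big\}.
$$
The $k+1$ intervals $(\delta^{j+1},\delta^j]$ are disjoint, while each $x$ belongs to at most $k$ cells. Hence $G^0,\dots,G^k$ cover $T\times\Gamma$.

Fix $j$, a ball $B\in\mathcal B_j$ and a cell $A$ of $Y$. We split the sum $\sum_{t\in B}m_t(A,G^j_t)$ into three parts.
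\begin{itemize}
\item The indices with $m_t(A)\leq\delta^{j+1}$ contribute at most $\delta^{j+1}N^j$.
\item If $\delta^{j+1}<m_t(A)\leq\delta^j$, then $A\cap G_t^j=\emptyset$, so these indices contribute nothing.
\item The remaining indices form the set $\Lambda=\{t\in B:m_t(A)>\delta^j\}$.
\end{itemize}
Suppose that $\Lambda\neq\emptyset$. Then $j\geq1$, because $m_t(A)\leq\|e_t\|_E^2=1$. We apply Lemma \ref{l:test}(2), and estimate separately the balls of level less than $j$ and those of level at least $j$:
$$
\delta^j|\Lambda|<\sum_{t\in\Lambda}m_t(A)\leq\|\chi_\Lambda\|_E^2\leq\max\big\{(N\delta)^{j-1},\,\delta^j|\Lambda|\big\}.
$$
The maximum must therefore be its first term, and $\Lambda$ contributes at most $(N\delta)^{j-1}$. In all cases,
$$
\sum_{t\in B}m_t(A,G_t^j)\leq\delta^{j+1}N^j+(N\delta)^{j-1}=\theta\,\delta^j|B|.
$$
Lemma \ref{l:test}(3) yields $\Pi(G^j)\leq2K\sqrt\theta$. Consequently,
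$$
1\leq\Pi(T\times\Gamma)\leq\sum_{j=0}^k\Pi(G^j)\leq2(k+1)K\sqrt\theta.\qedhere
$$
\end{proof}

\begin{remark}
In terms of the dimension $\alpha$ and the exponent $\lambda$, we have $\theta=\rho^\lambda+\rho^{\alpha-\lambda}$. This tends to zero with $\rho$ precisely when $0<\lambda<\alpha$. If the $N$ successors of each ball were represented by disjoint sets of relative measure $\delta$, as happens inside the Haar system, we would have $N\delta\leq1$, that is, $\alpha\leq\lambda$. In that range $E(k,N,\delta)$ is just $\ell_\infty(T)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
The unit vectors form a $1$-unconditional basis of $X_k$. The bound in Proposition \ref{p:complemented} does not depend on $N$ or $\delta$, so $X_k\prec\ell_1(H^1)\prec H^1$ by \eqref{sums}.

If $k\leq m$, the vectors of $E_{m,n}$ supported in a fixed ball of level $k$ form a $1$-complemented isometric copy of $E_{k,n}$. Taking duals and summing over $n$, we get $X_k\prec X_m$.

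If $k>m$, every finite $\ell_\infty$-sum of the spaces $E_{m,n}$ has multiplicity $m+1\leq k$. Lemma \ref{l:finite} and Theorem \ref{t:scales} then give
\begin{equation}\label{growth}
\min\big\{\gamma(E_{k,n}^*,X_m),\,\gamma(E_{k,n},X_m^*)\big\}\geq\frac{2^{n/2}}{2\sqrt2\,(k+1)}\qquad\text{for all }n.
\end{equation}
Since $\gamma(X_k,X_m)\geq\gamma(E_{k,n}^*,X_m)$ for every $n$, we conclude that $X_k\not\prec X_m$.
\end{proof}

\begin{corollary}\label{c:BMO}
Each of the spaces $H^1(\T)$, $(\sum H^1_n)_{\ell_1}$, $\VMO$ and $\BMO$ has infinitely many pairwise non-isomorphic complemented subspaces.
\end{corollary}

\begin{proof}
For $H^1(\T)$ we use Maurey's theorem. Each factorization in Proposition \ref{p:complemented} involves only finitely many Haar functions, so $X_k\prec(\sum H^1_n)_{\ell_1}$. The same proposition and \eqref{sums} show that $(\sum_nE_{k,n})_{c_0}\prec\VMO$, and these spaces are pairwise non-isomorphic because their duals are the $X_k$. Finally, $X_k^*\prec\BMO$ by duality, and \eqref{growth} shows that $X_k^*\not\prec X_m^*$ for $k>m$.
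\end{proof}

\begin{remark}
We do not know whether $H^1$ has uncountably many isomorphism types of complemented subspaces. The constants in Proposition \ref{p:complemented} grow with $k$, so it does not apply to infinite sums of different spaces $X_k$.
\end{remark}

\section{Hardy spaces in several variables}\label{s:bidisc}

In one variable, the invariant was the number of scales. In two variables, the dimension itself can be recovered. Let $H^1(\T^r)$ denote the closure of the analytic polynomials in $L_1(\T^r)$.

For $N\geq2$ and $0<z\leq w\leq1$, let $D(N,w,z)$ be the cell space on $[N]^2$ whose cells are the singletons, with weight $1$, the rows and the columns, with weight $w$, and the whole square, with weight $z$. Given $1\leq d\leq2$ and $n\geq1$, put $M=2^n$ and $L=\lceil M^{d-1}\rceil$, and define
$$
D_{d,n}=D\Big(M^6,\frac L{M^2},\frac L{M^3}\Big),\qquad Z_d=\Big(\sum_{n\geq1}D_{d,n}^*\Big)_{\ell_1}.
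$$
The weights of $D_{d,n}$ satisfy
\begin{equation}\label{slope}
\frac wz=M,\qquad\frac12M^{2-d}\leq\frac z{w^2}\leq M^{2-d}.
\end{equation}
Thus the points $\big(\log(w/z),\log(z/w^2)\big)$ stay close to a line of slope $2-d$.

\begin{theorem}\label{mainbidisc}
For $d,d'\in[1,2]$ we have $Z_d\prec H^1(\T^2)$, and $Z_d\prec Z_{d'}$ implies $d\leq d'$. Consequently, for every $r\geq2$, the space $H^1(\T^r)$ has exactly continuum many isomorphism types of complemented subspaces.
\end{theorem}

For the complementation we start from a tensor product, as in \cite{S}, and then restrict to a regular set of dimension $d$.

\begin{proposition}\label{p:bidisc}
For every $d\in[1,2]$ we have $Z_d\prec H^1(\T^2)$.
\end{proposition}

\begin{proof}
For closed subspaces $X\subset L_1(\mu)$ and $Y\subset L_1(\nu)$, let $X\otimes Y$ be the closure of their algebraic tensor product in $L_1(\mu\times\nu)$. By Fubini's theorem, operators between such subspaces satisfy $\|U_1\otimes U_2\|\leq\|U_1\|\|U_2\|$. We have $H^1(\T^2)=H^1(\T)\otimes H^1(\T)$. Hence \eqref{sums} and Maurey's theorem give
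$$
\ell_1(H^1(\T^2))=\ell_1(H^1(\T))\otimes H^1(\T)\prec H^1(\T^2).
$$
It is therefore enough to bound $\gamma(D_{d,n}^*,H^1(\T^2))$ by an absolute constant.

We first do this for $D=D(N,w,w^2)$, where $w<1$ is a power of $\frac12$. Let $g_i=r_i\xi_i$, $i\in[N]$, be the functions in the proof of Proposition \ref{p:complemented} for $k=1$ and $\delta=w$, and let $W$ be their span in $L_1$. This span is $C_0\sqrt2$-complemented in $H^1$, and by \eqref{khintchine} the norms of $L_1$ and $H^1$ are $2$-equivalent on it. So $\gamma(W,H^1(\T))$, and with it $\gamma(W\otimes W,H^1(\T^2))$, is bounded by an absolute constant.

Let $(\xi_j')$ be an independent copy of $(\xi_i)$, and consider the norm
$$
Q(b)=w^{-2}\,\E\Big(\sum_{i,j}|b_{ij}|^2\xi_i\xi_j'\Big)^{1/2}.
$$
Two applications of \eqref{khintchine}, with Minkowski's inequality in between, show that
$$
\tfrac14Q(b)\leq\Big\|w^{-2}\sum_{i,j}b_{ij}\,g_i\otimes g_j\Big\|_{L_1}\leq Q(b).
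$$
We check that $Q$ is equivalent to the norm of $D^*$. Moment estimates of this kind are known for $U$-statistics (cf. \cite{GLZ}), but a direct argument is short. We always have $Q(b)\leq w^{-1}\|b\|_2$. If $b$ is supported in a row or a column, then $Q(b)\leq w^{-1/2}\|b\|_2$, and if $b$ is supported in a point, then $Q(b)=\|b\|_2$. By \eqref{atoms}, $Q(b)\leq\|b\|_{D^*}$ for every $b$.

Conversely, let $\|a\|_D\leq1$ and $\Sigma=\sum|a_{ij}|^2\xi_i\xi_j'$. For all $i,j$,
$$
\E(\Sigma\mid\xi_i\xi_j'=1)\leq|a_{ij}|^2+w\sum_{j'}|a_{ij'}|^2+w\sum_{i'}|a_{i'j}|^2+w^2\|a\|_2^2\leq4.
$$
So the event $\{\Sigma\leq8\}$ has conditional probability at least $\frac12$ given $\xi_i\xi_j'=1$. It follows that
$$
\frac{w^2}2\sum_{i,j}|a_{ij}b_{ij}|\leq\E\Big(\chi_{\{\Sigma\leq8\}}\sum_{i,j}|a_{ij}b_{ij}|\xi_i\xi_j'\Big)\leq\sqrt8\,w^2Q(b).
$$
Thus $\|b\|_{D^*}\leq6Q(b)$, and $\gamma(D^*,H^1(\T^2))$ is bounded by an absolute constant.

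Now let $M=2^n$, $L=\lceil M^{d-1}\rceil$, $N=M^6$ and $w=M^{-2}$. Choose a set $F\subset[M]^2$ with exactly $L$ points in each row and each column; for instance, take the pairs whose difference modulo $M$ lies in a fixed set of $L$ residues. As $|F|=ML$ is comparable to $M^d$, this set plays the role of a regular subset of the square of dimension $d$. We identify $[NM]$ with $[N]\times[M]$, and define operators between $D_{d,n}=D(N,wL,w^2ML)$ and $D(NM,w,w^2)$ by
$$
(Ua)_{(i,p),(j,q)}=a_{ij}\chi_F(p,q),\qquad(Vy)_{ij}=\frac1{ML}\sum_{(p,q)\in F}y_{(i,p),(j,q)}.
$$
Then $U$ is an isometric embedding and $VU=\mathrm{id}$. Also, $V$ is a contraction. Indeed, $|(Vy)_{ij}|^2$ is at most the average of $|y_{(i,p),(j,q)}|^2$ over $F$. This handles the singletons and the square, while for a row it gives
$$
wL\sum_j|(Vy)_{ij}|^2\leq\frac1M\sum_{p\in[M]}w\sum_{j,q}|y_{(i,p),(j,q)}|^2\leq\|y\|^2.
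$$
Columns are treated in the same way. Hence $\gamma(D_{d,n}^*,D(NM,w,w^2)^*)=1$, and the first part of the proof applies.
\end{proof}

The next result says that, under a factorization, each of the two ratios in \eqref{slope} can move in only one direction.

\begin{proposition}\label{p:ratios}
Let $K\geq1$ and $\eta=(14K)^{-2}$. Let $E=D(N,w,z)$, where $z\leq\eta^3w$ and $z\sqrt N\geq1$, and let $Y$ be a finite $\ell_\infty$-sum of spaces $D(N_i,w_i,z_i)$. If $\gamma(E,Y)<K$, then for some $i$,
$$
\frac{w_i}{z_i}\geq\eta^3\,\frac wz\qquad\text{and}\qquad\frac{z_i}{w_i^2}\leq\eta^{-5}\frac z{w^2}.
$$
\end{proposition}

\begin{proof}
Take a factorization as in \eqref{factor}, with $T=[N]^2$. The hypotheses imply that
\begin{equation}\label{largeN}
w\sqrt N\geq\eta^{-2}\qquad\text{and}\qquad1\leq wN\leq\eta zN^2.
\end{equation}
In particular, $\|\chi_\Lambda\|_E^2\leq\max\{wN,z|\Lambda|\}$ for every $\Lambda\subset T$. As in the proof of Theorem \ref{t:scales}, Lemma \ref{l:test}(2) shows that every cell $A$ of $Y$ satisfies
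\begin{equation}\label{threebounds}
m_t(A)\leq1,\qquad\sum_{t\in T}m_t(A)\leq zN^2,\qquad\sum_{t:\,m_t(A)>z}m_t(A)\leq wN.
\end{equation}

In the rest of the proof we only consider pairs $(t,x)$ with $\pi_t(x)>0$. For such a pair and a cell $A\ni x$, let
$$
\varphi_t(A,x)=\omega(A)\,\pi_t(A)\,\frac{|u_t(x)|^2}{\pi_t(x)}.
$$
For $\Delta\subset\operatorname{supp}\pi_t$ we then have
\begin{equation}\label{density}
\sum_{x\in A\cap\Delta}\varphi_t(A,x)\pi_t(x)=\pi_t(A)\,m_t(A,\Delta).
\end{equation}
Each $x\in\Gamma$ lies in exactly four cells: $\{x\}$, a row $A_1(x)$, a column $A_2(x)$ and a square $S(x)$. We will estimate $\varphi_t$ on these cells, outside sets of small $\Pi$-measure.

\medskip
\noindent\emph{Step 1: two cells on which $\varphi_t$ is large.}
For a cell $A$ of $Y$, let $\Lambda_A=\{t:m_t(A)>\eta w\}$. Since $\eta w\geq z$, \eqref{threebounds} gives $|\Lambda_A|\leq N/\eta$. Call a row or a column of $T$ \emph{$A$-rich} if it contains more than $\sqrt N$ points of $\Lambda_A$. There are at most $\sqrt N/\eta$ rich rows, and at most as many rich columns. We say that $A$ is \emph{horizontal at $t$} if the row of $t$ is $A$-rich and its column is not. It is \emph{vertical at $t$} if the column of $t$ is $A$-rich and its row is not.

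A singleton is never horizontal or vertical. Indeed, from $|(Ua)(x)|\leq\|a\|_E\leq\|a\|_2$ we get $\sum_t|u_t(x)|^2\leq1$, and so $|\Lambda_{\{x\}}|\leq(\eta w)^{-1}\leq\sqrt N$.

Let $G$ be the set of pairs $(t,x)$ for which no cell $A\ni x$ is horizontal at $t$ with $\varphi_t(A,x)>\eta w$. Fix a row $B$ of $T$ and a cell $A$ of $Y$. We have $m_t(A,G_t)\leq\eta w$ when $t\notin\Lambda_A$, and also, by \eqref{density}, when $A$ is horizontal at $t$. At most $\sqrt N/\eta$ points $t\in B$ remain: if $B$ is not $A$-rich there are at most $\sqrt N$ of them, and otherwise each lies in an $A$-rich column. By \eqref{threebounds} and \eqref{largeN},
$$
\sum_{t\in B}m_t(A,G_t)\leq\eta wN+\sqrt N/\eta\leq2\eta w|B|.
$$
Lemma \ref{l:test}(3) gives $\Pi(G)\leq2K\sqrt{2\eta}$. The same argument applies to vertical cells, and no cell is both horizontal and vertical at $t$. So, outside a set of measure at most $4K\sqrt{2\eta}$,
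\begin{equation}\label{good1}
\varphi_t(A,x)>\eta w\quad\text{for at least two of the cells }A_1(x),\ A_2(x),\ S(x).
\end{equation}

\medskip
\noindent\emph{Step 2: $\varphi_t$ is small on the square.}
Call a cell $A$ \emph{heavy} if $\sum_{t\in T}m_t(A)>\eta zN^2$. Let $P_t$ be the union of the heavy cells with $m_t(A)\leq z$, and let $G'=\{(t,x):x\notin P_t\}$. For every cell $A$,
$$
\sum_{t\in T}m_t(A,G_t')\leq\eta zN^2.
$$
This is clear if $A$ is not heavy. If it is heavy, only the indices with $m_t(A)>z$ contribute, and we use \eqref{threebounds} and \eqref{largeN}. Lemma \ref{l:test}(3), with the partition $\{T\}$, gives $\Pi(G')\leq2K\sqrt\eta$.

Fix a square $S$ of $Y$, and let $\kappa$ be the sum of $\omega(S)/\omega(A)$ over the heavy cells $A\subset S$. As each point of $S$ lies in four cells,
$$
\kappa\,\eta zN^2\leq\sum_{t\in T}\sum_{A\subset S}\frac{\omega(S)}{\omega(A)}m_t(A)=4\sum_{t\in T}m_t(S)\leq4zN^2.
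$$
By the definition of $P_t$, it follows that $m_t(S,P_t)\leq\kappa z\leq4z/\eta$. Summing \eqref{density} over the squares, we obtain
$$
\sum_{x\in P_t}\varphi_t(S(x),x)\pi_t(x)\leq4Kz/\eta\qquad\text{for every }t.
$$
By Markov's inequality, outside a set of measure at most $2K\sqrt\eta+4K\eta$,
\begin{equation}\label{good2}
\varphi_t(S(x),x)\leq z/\eta^2.
\end{equation}

\medskip
\noindent\emph{Step 3: comparison of the four cells.}
Let
$$
\psi_t(x)=\frac{\pi_t(A_1(x))\,\pi_t(A_2(x))}{\pi_t(x)\,\pi_t(S(x))}.
$$
A point of a square $S$ is determined by its row and its column, so $\sum_{x\in S}\psi_t(x)\pi_t(x)\leq\pi_t(S)$. Hence, outside a set of measure at most $K\eta$,
\begin{equation}\label{good3}
\psi_t(x)\leq1/\eta.
\end{equation}

The exceptional sets have total measure at most $13K\sqrt\eta<1\leq\Pi(T\times\Gamma)$. We can therefore fix a pair $(t,x)$ satisfying \eqref{good1}, \eqref{good2} and \eqref{good3}. Suppose that $x$ belongs to the $i$-th summand of $Y$. Let $\varphi_0,\varphi_1,\varphi_2,\varphi_3$ be the values of $\varphi_t(\cdot,x)$ at $\{x\}$, $A_1(x)$, $A_2(x)$ and $S(x)$. Since $\varphi_3\leq z/\eta^2\leq\eta w$, condition \eqref{good1} forces $\varphi_1,\varphi_2>\eta w$. Moreover, $\varphi_0=|u_t(x)|^2\leq1$. Consequently,
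$$
\eta^3\frac wz\leq\frac{\varphi_1}{\varphi_3}=\frac{w_i\,\pi_t(A_1(x))}{z_i\,\pi_t(S(x))}\leq\frac{w_i}{z_i}
$$
and
$$
\eta^4\frac{w^2}z\leq\frac{\varphi_1\varphi_2}{\varphi_0\varphi_3}=\frac{w_i^2}{z_i}\,\psi_t(x)\leq\frac1\eta\,\frac{w_i^2}{z_i}.
$$
These are the required inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainbidisc}]
The first assertion is Proposition \ref{p:bidisc}. Suppose that $\gamma(Z_d,Z_{d'})<K$, and let $\eta=(14K)^{-2}$. If $M=2^n\geq\eta^{-3}$, then $E=D_{d,n}$ satisfies the hypotheses of Proposition \ref{p:ratios}. By Lemma \ref{l:finite}, $\gamma(E,Y)<K$ for some finite $\ell_\infty$-sum $Y$ of the spaces $D_{d',n'}$. Proposition \ref{p:ratios} and \eqref{slope} then provide $M'=2^{n'}$ such that
$$
M'\geq\eta^3M\qquad\text{and}\qquad\tfrac12(M')^{2-d'}\leq\eta^{-5}M^{2-d}.
$$
Since $0\leq2-d'\leq1$, we get $M^{d-d'}\leq2\eta^{-8}$. This holds for arbitrarily large $M$, so $d\leq d'$.

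In particular, the spaces $Z_d$, $1\leq d\leq2$, are pairwise non-isomorphic. For $r>2$, integration in the last $r-2$ variables projects $H^1(\T^r)$ onto $H^1(\T^2)$. Finally, a separable Banach space has at most continuum many closed subspaces.
\end{proof}

\end{document}
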